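\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gvp}{\varphi}
\newcommand{\detp}{\det\nolimits'}
\newcommand{\dett}{\det\nolimits_2}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\title[Extremal Determinants on Three-Manifolds]%
{Existence of Extremal Metrics for the Determinant of the Laplacian on Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed three-manifold. We prove that every conformal class on $M$
contains a smooth metric which maximizes the zeta-regularized determinant of the
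Laplacian among the metrics of that class with given volume. No assumption is made
on the curvature or the topology. This carries the existence theorem of Osgood,
Phillips and Sarnak over from surfaces to dimension three. The proof combines the
Kontsevich-Vishik trace with the positive mass theorem.

On orientable manifolds, maximizers exist for the Hodge Laplacian in every degree.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension three, with
distance $d$, volume element $dv$ and Laplacian $\Delta=\Delta_g\ge0$.
A Schr\"odinger operator is an operator $L=\Delta+U$ with $U$ smooth and real.
An example is the conformal Laplacian $Y=\Delta+\Sc/8$, where $\Sc$ is the scalar curvature.
For $L\ge0$ we put $\det L=\exp(-\zeta_L'(0))$, where $\zeta_L$ is the zeta function of the
positive eigenvalues, and we write $\detp$ if there is a kernel.
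Since $\zeta_\Delta(0)=-1$, the quantity
$$D(g)=\vol(g)^{-2/3}\,\detp\Delta_g$$
is invariant under scaling of $g$.

Kontsevich and Vishik introduced their trace $\TR$ as a tool for the study of such
determinants \cite{KV}. In odd dimensions it is defined on the even-even
pseudodifferential operators, which include the inverses of elliptic differential
operators. Maniccia, Schrohe and Seiler showed that it is the only trace on this class
which extends the operator trace \cite{MSS}. In our situation it is quite explicit.
If $L>0$, the Green function of $L$ is positive, and near the diagonal it has the Hadamard form
\begin{equation}\label{had}
G_L(x,y)=\frac{\alpha(x,y)}{4\pi d(x,y)}+\beta(x,y)
\end{equation}
with smooth symmetric functions $\alpha,\beta$ and $\alpha(x,x)=1$. The {\em mass} of $L$,
\begin{equation}\label{mass}
m_L(x)=\beta(x,x)=\int_0^\infty\big(e^{-tL}(x,x)-(4\pi t)^{-3/2}\big)\,dt,
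\end{equation}
is the value at $s=1$ of the continuation of $L^{-s}(x,x)$. It is the density of the
Kontsevich-Vishik trace of $L^{-1}$, and for smooth $f$
\begin{equation}\label{var}
\frac d{dt}\Big|_{t=0}\log\det(L+tf)=\TR(fL^{-1})=\int f\,m_L\,dv .
\end{equation}
Moreover, if $u>0$ is smooth, then $\hat L=u^{-5}Lu$ is a Schr\"odinger operator for the metric $u^4g$, and
\begin{equation}\label{conf}
m_{\hat L}=u^{-2}m_L,\qquad \det\hat L=\det L .
\end{equation}
The last identity holds because $\Tr(fL^{-s})$ vanishes at $s=0$ in odd dimensions.
For these facts see \cite{KV,Ok,PR}.

A basic problem is to single out distinguished metrics as extremals of determinants.
Osgood, Phillips and Sarnak \cite{OPS}, extending work of Onofri \cite{On},
proved that on a closed surface the determinant of the Laplacian
attains a maximum in each conformal class with fixed area, namely at constant curvature.
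Branson, Chang and Yang \cite{BCY} and Chang and Yang \cite{CY} obtained extremals for
conformally covariant operators on four-manifolds, under a bound on a conformal invariant.
All of this rests on local formulas of Polyakov type for the conformal variation.

In dimension three there is no such formula for $D$. Richardson \cite{Ri} showed that $g$ is
critical for $D$ in its conformal class if and only if the mass of $\Delta_g$, formed with the
inverse on functions of mean zero, is constant. He also found examples of local maxima.
Okikiolu \cite{Ok} used $\TR$ to analyze the Hessian in all odd dimensions. She proved that the round
$S^3$ is a local maximum under all deformations of fixed volume,
that the round $S^7,S^{11},\ldots$ are saddle points,
and that there are no local maxima in dimensions $5,9,\ldots$

These results concern the neighborhood of a critical metric which is given in advance.
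Whether every conformal class on a three-manifold contains a maximizing metric
appears to have remained open. We show here that it does.
In particular, every class contains a metric for which the Kontsevich-Vishik density of
$\Delta^{-1}$ is constant. We do not identify the maximizers. An example at the end
shows that, in contrast to surfaces, they need not be unique, nor flat when the class contains a flat metric.

The outline of the argument is that of the solution of the Yamabe problem by Aubin and
Schoen, see \cite{LP}: compactness can only fail at a level determined by the sphere, and a test function
shows that this level is exceeded. Here, however, the level belongs to an operator whose mass vanishes identically, so
Schoen's term is absent and the next one decides. A similar phenomenon is known from the
Brezis-Nirenberg problem \cite{Dr,FKK}. We compute this term for an arbitrary extremal on the sphere,
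and the positive mass theorem allows us to make it favorable. We use the conformal invariants
$$D_{\max}(M,g)=\sup_{u>0}D(u^4g),\qquad
\Lambda(M,g)=\sup\{\det(\Delta+U):\ \Delta+U>0\},$$
and $S^3$ always carries the round metric.

\medskip\noindent{\bf Theorem.}
\begin{enumerate}[(a)]
\item The supremum $D_{\max}(M,g)$ is attained by a smooth metric.
Unless $(M,g)$ is conformally diffeomorphic to $S^3$, the maximizers of volume one form a compact set
in the $C^\infty$ topology.
\item The supremum $\Lambda(M,g)$ is attained by exactly one operator, which is the only positive
Schr\"odinger operator with $m_L\equiv0$. We have
$$\frac{D_{\max}(M,g)}{\Lambda(M,g)}\ \ge\ \frac{D_{\max}(S^3)}{\Lambda(S^3)},$$
with equality only if $(M,g)$ is conformally diffeomorphic to $S^3$.
\item Let $M$ be orientable and $0\le p\le 3$. Then the determinant of the Hodge Laplacian on $p$-forms attains a
maximum among the smooth metrics conformal to $g$ with given volume.
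\end{enumerate}

\section{Proof}

We prove (a) and (b) together. All functions are real, and we omit $dv$ from integrals over $M$.

\step{A formula for the determinant.}
Fix a Schr\"odinger operator $L>0$ and give $H^1=H^1(M)$ the scalar product $(f,h)=\int fLh$.
For smooth $V$ the operator $K_V=L^{-1}V$ is self-adjoint on $H^1$, with $(K_Vf,h)=\int Vfh$.
Its Hilbert-Schmidt norm is given by
$$\|K_V\|_{HS}^2=\iint G_L(x,y)^2\,V(x)V(y).$$
By \eqref{had}, $G_L^2$ is the kernel of an elliptic pseudodifferential operator with principal symbol
$1/(8|\xi|)$. This operator is non-negative. It is also injective, since an element $V$ of its null space is smooth
and has $K_V=0$. Hence $\|K_V\|_{HS}$ is equivalent to the norm of $V$ in
$$\cV=H^{-1/2}(M),$$
and $K_V$ is defined for all $V\in\cV$. If $V_n\to V$ weakly in $\cV$, then $V_nf\to Vf$ in $H^{-1}$
for smooth $f$, by Rellich's theorem. Therefore
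\begin{equation}\label{strong}
K_{V_n}f\to K_Vf\quad\text{in $H^1$ for every }f\in H^1 .
\end{equation}

For $\mu<1$ let $\phi(\mu)=-\mu-\log(1-\mu)\ge0$. If $K_V<1$ has the eigenvalues $\mu_j$, then
$\sum\phi(\mu_j)=-\log\dett(1-K_V)$, where $\dett$ is the regularized Fredholm determinant \cite{Si}. We put
$$E_L(V)=\int m_LV+\sum_j\phi(\mu_j).$$
For smooth $V$ with $K_V<1$ we have
\begin{equation}\label{fred}
\log\det(L-V)=\log\det L-E_L(V);
\end{equation}
compare \cite{HL} for formulas of this type. Indeed, $m_{L-tV}-m_L$ is the diagonal of the kernel
of $tL^{-1}V(L-tV)^{-1}$, which has order $-4$. So \eqref{var} gives
$$\frac d{dt}\log\det(L-tV)=-\int m_LV-\Tr\big(tK_V^2(1-tK_V)^{-1}\big)=-\frac d{dt}E_L(tV).$$

Let $\cA$ be the set of all $V\in\cV$ for which the largest eigenvalue of $K_V$ is simple and equal to one.
For $V\in\cA$ with corresponding eigenfunction $u$ we define
$$S_L(V)=\sum_{\mu_j\ne1}\phi(\mu_j),\qquad Q_L(u)=\frac{(u,u)}{\|u\|_{L^6}^2},\qquad
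F_L(V)=S_L(V)+\log Q_L(u).$$
We extend $F_L$, homogeneous of degree zero, to the open cone $\R_+\cA$.
If $\mu$ is the largest eigenvalue of $K_V$ and $P$ the eigenprojection, the first term of $F_L$ is
\begin{equation}\label{N}
-\log\dett(1-N),\qquad N=\mu^{-1}K_V-P .
\end{equation}
Thus $F_L$ is a smooth function. It is bounded below by Sobolev's inequality.

The smooth potentials are dense in $\cA$. They are precisely the functions $V=(Lu)/u$ with $u>0$ smooth,
because the ground state of a Schr\"odinger operator is simple and positive. For these we claim that
\begin{equation}\label{key}
\log D(u^4g)=1+\log\det L-\int m_LV-F_L(V).
\end{equation}
For $0\le t<1$ the operator $u^{-5}(L-tV)u=\Delta_{u^4g}+(1-t)u^{-4}V$ is positive.
Its lowest eigenvalue is $(1-t)(u,u)/\|u\|_{L^6}^6+O((1-t)^2)$. By \eqref{conf},
$$\lim_{t\to1}\frac{\det(L-tV)}{1-t}=\frac{(u,u)}{\|u\|_{L^6}^6}\,\detp\Delta_{u^4g}=Q_L(u)\,D(u^4g).$$
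By \eqref{fred} the same limit is $\det L\cdot\exp(1-\int m_LV-S_L(V))$. This proves \eqref{key}.

Two simple observations will be used repeatedly. First, a bound on $\sum\phi(\mu_j)$ confines the $\mu_j$ to a compact
subinterval of $(-\infty,1)$, on which $\phi(\mu)$ is comparable to $\mu^2$.
Secondly, let $K_n$ and $K$ be compact self-adjoint operators on possibly different Hilbert spaces.
Suppose that, for $f,h$ in a dense subspace, we have vectors $J_nf,J_nh$, defined for large $n$ and
depending linearly on $f,h$, with
\begin{equation}\label{J}
(J_nf,J_nh)\to(f,h),\qquad (K_nJ_nf,J_nh)\to(Kf,h).
\end{equation}
By the min-max principle, the $j$-th largest positive eigenvalue of $\pm K$ is then at most the
lower limit of that of $\pm K_n$. By Fatou's lemma, $\sum\phi(\mu_j)$ is lower semicontinuous
under such limits, whether or not the largest eigenvalue is omitted.

\step{Regularity.}
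Let $\Phi$ be $E_L$ or $F_L$, and let $V$ be a critical point of $\Phi$. We show that $V$ is smooth, and
that any sequence of critical points which tends to $V$ in $\cV$ does so in $C^\infty$.

The Hessian $\Phi''$ at $V$ has the following property:
\begin{equation}\label{gard}
\liminf\Phi''(Z_n,Z_n)>0\quad\text{if $\|Z_n\|_\cV=1$ and $Z_n\to0$ weakly}.
\end{equation}
For $E_L$ the Hessian is $\Tr\big(((1-K_V)^{-1}K_Z)^2\big)$, which is even positive definite.
For $F_L$ we may assume $V\in\cA$. Denote derivatives in the direction $Z_n$ by dots.
By \eqref{strong}, $K_{Z_n}u\to0$. The formulas of perturbation theory for a simple eigenvalue then show
that $\dot\mu,\ddot\mu$ tend to zero, and so do $\dot u,\ddot u$ in $H^1$, with $u$ normalized.
Hence the Hessian of $\log Q_L(u)$ tends to zero, and $\dot N-K_{Z_n}$ and $\ddot N$ tend to zero
in Hilbert-Schmidt norm. The Hessian of \eqref{N} is therefore
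$$\Tr\big(((1-N)^{-1}\dot N)^2\big)+\Tr\big(N(1-N)^{-1}\ddot N\big)\ge c\,\|K_{Z_n}\|_{HS}^2-o(1)$$
with $c>0$, which gives \eqref{gard}.

Let $\Pi_n$ be $n$ times the spectral projection of $\Delta$ for $[0,n]$.
For some $n$, the operator $\Phi''+\Pi_n:\cV\to\cV^*$ is coercive.
Otherwise there would be unit vectors $Z_n$ with $\Phi''(Z_n,Z_n)+\int Z_n\Pi_nZ_n\le1/n$.
They would tend weakly to zero, contradicting \eqref{gard}. We fix such a $\Pi=\Pi_n$.

Now we use a variant of Angenent's parameter trick \cite{An}. Let $\chi_t$ be the flow of a smooth vector field $X$, and let
$\Phi_t$ be the functional formed with $\chi_t^*g$ and $\chi_t^*L$. Here we regard potentials as distributional
densities, so that the bilinear form of a potential does not involve the metric.
The scalar product on $H^1$, the volume element and the mass depend smoothly on $t$.
Hence $\Phi_t(Z)$ is smooth in $(t,Z)$. The map $(t,Z)\mapsto(t,\Phi_t'(Z)+\Pi Z)$ has a
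smooth inverse $(t,\Xi(t,\cdot))$ near $(0,V)$. The pullback $\chi_t^*V$ is a critical point of $\Phi_t$, and it depends
continuously on $t$ in $\cV$. Consequently, for small $t$,
$$\chi_t^*V=\Xi(t,\Pi\chi_t^*V).$$
As $\Pi$ is smoothing, the right hand side is a smooth curve in $\cV$. So all iterated Lie derivatives of $V$ along $X$
belong to $\cV$. Since $X$ is arbitrary, $V$ is smooth.
The same identity, with the same $\Xi$, holds for all critical points close to $V$.
Differentiating it at $t=0$ gives the assertion on sequences.

\step{The operator of mass zero.}
By \eqref{mass} and the heat kernel expansion, $m_{\Delta+\lambda}=-\sqrt\lambda/(4\pi)+O(\lambda^{-1/2})$ uniformly on $M$.
We fix $A=\Delta+\lambda>0$ with $m_A<0$ and put $h=\sqrt{-m_A}$. If $A^{-1}V<1$, then
$$\int m_AV=-\int Vh^2\ge-\int hAh .$$
So $E_A$ is bounded below, and $\sum\phi(\mu_j)$ is bounded along a minimizing sequence.
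By the two observations above, the sequence has a weak limit point $V$ with $A^{-1}V<1$ which minimizes $E_A$.
This $V$ is smooth. By \eqref{fred}, $A-V$ maximizes the determinant, and by \eqref{var} its mass vanishes.
Conversely, every positive Schr\"odinger operator of mass zero gives a critical point of $E_A$.
There is only one such point, since $E_A$ is strictly convex. This proves the first statement in (b).

From now on $L$ denotes this operator. It is conformally covariant by \eqref{conf}. We put
$\kappa(M)=\inf F_L$. Formula \eqref{key} shows that smooth minimizers of $F_L$ correspond to maximizers of $D$, and that
\begin{equation}\label{kappa}
D_{\max}(M,g)/\Lambda(M,g)=e^{1-\kappa(M)}.
\end{equation}

On the sphere we shall use stereographic projection. The round metric becomes $b^4dx^2$ with $b^2=2/(1+|x|^2)$.
We transplant functions, potentials and kernels to $\R^3$ by multiplying them by $b$, $b^4$ and $b(x)b(y)$, respectively.
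Then $Y$ becomes the Euclidean Laplacian, $H^1$ becomes $\dot H^1(\R^3)$, and $L^2(S^3)$ becomes $L^2(\rho)$ with
$d\rho=b^4dx$. The $L^6$ norm and $\int Vfh$ are preserved, and $G_Y$ becomes
$$G_0(x,y)=\frac1{4\pi|x-y|}.$$
In particular $m_Y=0$, so that $L=Y$ on $S^3$.

The positive mass theorem enters in the following form \cite{SY,Sc}, see also \cite{LP}.
If $Y>0$, then $m_Y\ge0$, and $m_Y$ has a zero only if $(M,g)$ is conformally diffeomorphic to $S^3$.
It implies:
\begin{equation}\label{pmt}
\text{Unless $(M,g)$ is conformal to $S^3$, the function $L-Y$ is positive somewhere.}
\end{equation}
For if $L-Y\le0$ everywhere, then $Y\ge L>0$, and the resolvent identity gives
$$m_Y(x)=m_L(x)+\int G_L(x,\cdot)\,(L-Y)\,G_Y(\cdot,x)\le0 .$$

\step{Concentration and compactness.}
Let $V_n\in\cA$ be a sequence on which $F_L$ is bounded. Put $K_n=K_{V_n}$ and normalize the eigenfunctions by $\|u_n\|_{L^6}=1$.
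Both terms of $F_L$ are bounded below, so both are bounded. Hence $u_n$ is bounded in $H^1$, $V_n$ is bounded in $\cV$, and
\begin{equation}\label{gap}
1-K_n\ge c>0\quad\text{on the orthogonal complement of }u_n .
\end{equation}
We claim that a subsequence has one of the following two properties.
\begin{itemize}
\item[(C)] $V_n$ tends weakly to some $V\in\cA$, $u_n$ tends in $H^1$ to its eigenfunction,
and $S_L(V)\le\liminf S_L(V_n)$.
\item[(B)] $u_n\to0$ in $L^2$, and there is a $V$ in the set $\cA$ of the sphere with $F_Y(V)\le\liminf F_L(V_n)$.
\end{itemize}

We may assume that $u_n$ and $V_n$ have weak limits $u$ and $V$. Suppose first that $u\ne0$.
Then $K_nu_n=u_n$ and \eqref{strong} give $K_Vu=u$. Property \eqref{J} holds with $J_n$ the identity.
Together with \eqref{gap} it shows that $V\in\cA$ and $S_L(V)\le\liminf S_L(V_n)$.
Since $((1-K_n)u,u)\to0$, \eqref{gap} also yields $u=c_nu_n+o(1)$ in $H^1$ with bounded $c_n$.
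Taking weak limits we find $c_n\to1$. Thus (C) holds.

Now suppose that $u=0$, so that $u_n\to0$ in $L^2$. Choose a cut-off function $\chi$ in a chart with
$\|\chi u_n\|_{L^6}$ bounded away from zero along a subsequence. We apply to $\chi u_n$ the refined Sobolev inequality
on $\R^3$ \cite{GMO,Le},
$$\|f\|_{L^6}\le C\,\|\nabla f\|_{L^2}^{1/3}\Big(\sup_{\eps>0}\eps^{1/2}\|e^{-\eps^2\Delta}f\|_{L^\infty}\Big)^{2/3}.$$
It provides points $x_n$ and scales $\eps_n$ such that $\eps_n^{1/2}(\chi u_n)(x_n+\eps_n\,\cdot)$ has a non-zero weak limit.
Since $u_n\to0$ in $L^2$, we have $\eps_n\to0$. We may assume that $x_n$ converges to a point of the support of $\chi$ and,
after a linear change of coordinates, that $g$ is Euclidean at this point. Changing notation, we obtain
$$\tilde u_n=\eps_n^{1/2}u_n(x_n+\eps_n\,\cdot)\to u\ne0\quad\text{weakly in }H^1_{\rm loc},\qquad u\in\dot H^1(\R^3).$$
For $f$ with compact support in $\R^3$ let $J_nf=\eps_n^{-1/2}f((\cdot-x_n)/\eps_n)$, and define $\tilde V_n$ by
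$\langle\tilde V_n,f\rangle=\eps_n^{-1/2}\int V_n\,J_nf$. Scaling shows that
$$|\langle\tilde V_n,f\rangle|\le C\big(\|f\|_{\dot H^{1/2}}+\eps_n^{1/2}\|f\|_{L^2}\big).$$
So a subsequence of $\tilde V_n$ converges weakly in $H^{-1/2}_{\rm loc}$ to some $V\in\dot H^{-1/2}(\R^3)$.
On $\R^3$ we have $\|K_V\|_{HS}^2=\frac18\|V\|^2_{\dot H^{-1/2}}$. Approximation by test functions
therefore shows that $V$ is the transplant of an element of $H^{-1/2}(S^3)$.

Property \eqref{J} holds on $C_c^\infty(\R^3)$ with $K=K_V$. For such $f$, the products $\tilde u_nf$ converge in $H^{1/2}$,
so we can pass to the limit in $(u_n,J_nf)=\langle\tilde V_n,\tilde u_nf\rangle$. This gives $Ku=u$.
As before, $V$ belongs to the set $\cA$ of the sphere, and $S_Y(V)\le\liminf S_L(V_n)$.
Finally, choose $f\in C_c^\infty$ within a small distance $\eta$ of $u$ in $\dot H^1$. Then
$$((1-K_n)J_nf,J_nf)\to((1-K)f,f)=O(\eta^2).$$
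By \eqref{gap}, $J_nf$ is within $O(\eta)$ of a multiple of $u_n$ for large $n$.
Since $Q_L(J_nf)\to Q_Y(f)$ and $\eta$ is arbitrary, $Q_L(u_n)\to Q_Y(u)$. Thus (B) holds.

For $M=S^3$ and a minimizing sequence, each of the two alternatives yields a minimizer of $F_Y$.
It is smooth, so (a) is proved for the sphere.

\step{The strict inequality.}
We now assume that $(M,g)$ is not conformal to $S^3$ and prove that
\begin{equation}\label{strict}
\kappa(M)<\kappa(S^3).
\end{equation}
Take a minimizer of $F_Y$ in the set $\cA$ of the sphere. It is positive somewhere, since it has a positive eigenvalue.
We project stereographically from such a point and denote the transplanted potential by $W$. Then
$$w=\lim_{x\to\infty}|x|^4W(x)>0 .$$
Let $u_0$ be the positive eigenfunction with $\|u_0\|_{L^6}=1$.

For a real kernel $G\in L^2(\rho\otimes\rho)$ consider the Hilbert-Schmidt operator
$$T_Gf(x)=\int G(x,y)W(y)f(y)\,dy\quad\text{on }L^2(\rho).$$
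The operator $T_{G_0}$ has the same non-zero eigenvalues as $K_W$, with the same algebraic multiplicities.
So for $G$ near $G_0$ there is a simple eigenvalue $\mu$ near $1$. Let $P$ be its Riesz projection and $f$ the eigenfunction
with $\int fu_0^5\,dx=1$. The function
$$\Theta(G)=-\log\dett(1-\mu^{-1}T_G+P)+\log\Big(\mu^{-1}\int Wf^2\,dx\Big)$$
is smooth near $G_0$, and $\Theta(G_0)=\kappa(S^3)$. Its differential $\theta$ at $G_0$ satisfies
\begin{equation}\label{theta}
\theta(G)=\iint B\,G\,d\rho\,d\rho\quad\text{with}\quad |B(x,y)|\le\frac C{|x-y|}.
\end{equation}
To see this, return to the sphere and let $N=Y^{-1}W-P$. Since $(1-P)\dot P(1-P)=0$, the derivative of $P$ does not
contribute to the derivative of the determinant. The derivatives of $\mu$ and of $\int Wf^2$ are pairings of $G$ with smooth kernels. Hence
$\theta(G)$ is the trace of the product of $G$ with the sum of $WN(1-N)^{-1}$ and a smoothing operator.
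That sum is a pseudodifferential operator of order $-2$. Its kernel is bounded by a multiple of the inverse of the chordal
distance $b(x)b(y)|x-y|$, which gives \eqref{theta}. We use \eqref{theta} to define $\theta(G)$ whenever $G/|x-y|$ is integrable.

The decisive computation is
\begin{equation}\label{coef}
\theta(k)=-\frac{\pi^2}8\,w\qquad\text{for }k(x,y)=\frac{|x-y|}{8\pi}.
\end{equation}
Let $\psi$ be the transplant of a smooth potential on $S^3$, and put
$$k_\psi(x,y)=\int G_0(x,z)\psi(z)G_0(z,y)\,dz .$$
The operator $Y_t=Y+t\psi$ has the Green function $G_0-tk_\psi+O(t^2)$ and the mass $-tk_\psi(x,x)+O(t^2)$.
With the corresponding $\mu_t$ and $f_t$, formula \eqref{key}, applied to $Y_t$, reads
$$\Theta(G_{Y_t})=1+\log\det Y_t-\frac1{\mu_t}\int m_{Y_t}W\,dx-\log D(f_t^4dx^2)+2\log\|f_t\|_{L^6}.$$
Three of these terms are stationary at $t=0$: the determinant of $Y_t$ because $m_Y=0$, the term with $D$ because
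$u_0^4dx^2$ is a maximizer, and the last term by the normalization of $f_t$. We conclude that
\begin{equation}\label{EL}
\theta(k_\psi)=-\int W(x)\,k_\psi(x,x)\,dx .
\end{equation}
Choose $h\in C_c^\infty(\R^3\setminus\{0\})$ with $\int h\,|x|^{-4}dx=\pi^2/8$, and let $\psi=8\sqrt\Delta\,h$.
Off the support of $h$ we have $\psi(z)=-8\pi^{-2}\int h(x)|z-x|^{-4}dx$. Hence $\psi(0)=-1$, and for each $R>0$
the function $\psi_R=\psi(\cdot/R)$ is the transplant of a smooth potential on $S^3$.
Convolution with $G_0^2$ is the inverse of $8\sqrt\Delta$, so $k_{\psi_R}(x,x)=Rh(x/R)$. Therefore
$$k_{\psi_R}(x,y)=\frac R2\Big(h\big(\tfrac xR\big)+h\big(\tfrac yR\big)\Big)
-\frac12\int\psi\big(\tfrac zR\big)\big(G_0(x,z)-G_0(y,z)\big)^2dz .$$
Plancherel's theorem gives $\int(G_0(x,z)-G_0(y,z))^2dz=2k(x,y)$.
Thus $k_{\psi_R}\to k$ pointwise as $R\to\infty$, and $|k_{\psi_R}|\le C(|x|+|y|)$.
The quotient $(|x|+|y|)/|x-y|$ is integrable for $\rho\otimes\rho$. By dominated convergence and \eqref{EL},
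$$\theta(k)=-\lim_{R\to\infty}\int R^4W(Rx)h(x)\,dx=-w\int h\,|x|^{-4}dx,$$
which is \eqref{coef}.

We now concentrate $W$ on $M$. By \eqref{pmt} there is a point $x_0$ where $L-Y$ is positive.
After a conformal change of $g$ we may assume that $\Ric(x_0)=0$. Writing $L=\Delta+U$, we then have $a=U(x_0)>0$.
In dimension three the whole curvature tensor vanishes at $x_0$, so $g_{ij}=\delta_{ij}+O(|x|^3)$ in normal coordinates
on a small ball $|x|<\delta$. With $r=|x|+|y|$ it follows that $d=|x-y|(1+O(r^3))$. The first two Hadamard coefficients give
$$\alpha(x,y)=1+\tfrac1{12}\Ric_y(v,v)+\tfrac12\big(U-\tfrac16\Sc\big)(y)\,d^2+O(d^3),\qquad v=\exp_y^{-1}x,$$
so that $\alpha=1+ad^2/2+O(r^3)$. The function $\beta$ in \eqref{had} is symmetric and vanishes on the diagonal, hence $\beta=O(d^2)$.
Altogether,
\begin{equation}\label{green}
G_L=G_0+a\,k+O\big(r^3/|x-y|\big).
\end{equation}

Let $\Omega=\{|x|<\delta/\eps\}$. Define $V_\eps\in L^\infty(M)$ by $V_\eps\,dv=\eps^{-2}W(x/\eps)\,dx$ on $|x|<\delta$
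and by zero elsewhere. Put $G_\eps(x,y)=\eps G_L(\eps x,\eps y)$ on $\Omega\times\Omega$ and $G_\eps=0$ elsewhere.
With $\sigma=\min\{1,\eps r\}$, we obtain from \eqref{green} the estimates
$$|G_\eps-G_0|\le\frac{C\sigma^2}{|x-y|},\qquad
\big|G_\eps-G_0-a\eps^2k\,1_{\Omega\times\Omega}\big|\le\frac{C\sigma^3}{|x-y|}$$
on all of $\R^3\times\R^3$. Since $\int|x-y|^{-2}d\rho(y)\le C(1+|x|)^{-2}$, we have by symmetry
$$\iint\frac{\sigma^j}{|x-y|^2}\,d\rho\,d\rho\le C\int\frac{\min\{1,\eps|x|\}^j}{(1+|x|)^6}\,dx
=\begin{cases}O(\eps^3|\log\eps|),&j=3,\\ O(\eps^3),&j=4.\end{cases}$$
In particular, the square of the norm of $G_\eps-G_0$ is $O(\eps^3)$. Moreover $\rho(\R^3\setminus\Omega)=O(\eps)$.
Taylor's formula, \eqref{theta} and \eqref{coef} now yield
\begin{equation}\label{exp}
\Theta(G_\eps)=\kappa(S^3)-\frac{\pi^2}8\,a\,w\,\eps^2+O(\eps^3|\log\eps|).
\end{equation}

Restriction to $|x|<\delta$ and rescaling identify the non-zero eigenvalues of $K_{V_\eps}$, including
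algebraic multiplicities, with those of $T_{G_\eps}$. For small $\eps$ the eigenvalue $\mu$ is therefore the largest one, and
$V_\eps/\mu\in\cA$. The first term of $\Theta(G_\eps)$ is $S_L(V_\eps/\mu)$.
The eigenfunction $u$ on $M$ can be normalized so that $\eps^{1/2}u(\eps x)=f(x)$ on $\Omega$, while $f=0$ outside $\Omega$.
Then $(u,u)=\mu^{-1}\int Wf^2dx$. As $dv=(1+O(|x|^3))\,dx$, H\"older's inequality gives
$$1=\int_\Omega fu_0^5\,dx\le\|u\|_{L^6}\Big(\int_\Omega u_0^6\,(1+C\eps^3|x|^3)\,dx\Big)^{5/6}
\le\|u\|_{L^6}\big(1+O(\eps^3|\log\eps|)\big).$$
Hence $\kappa(M)\le F_L(V_\eps/\mu)\le\Theta(G_\eps)+O(\eps^3|\log\eps|)$.
Since $aw>0$, \eqref{strict} follows from \eqref{exp}. In view of \eqref{kappa}, this proves (b).

For a minimizing sequence of $F_L$, inequality \eqref{strict} rules out alternative (B).
So (C) holds, and the limit $V$ is a minimizer. It is smooth and thus defines a maximizer of $D$.
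If the $V_n$ are minimizers themselves, we have in addition $S_L(V_n)\to S_L(V)$.
Each term of this sum is lower semicontinuous, so the sequence of its terms converges in $\ell^1$.
As $\phi(\mu)$ is comparable to $\mu^2$ on the relevant interval, $\|K_n\|_{HS}\to\|K_V\|_{HS}$.
Therefore $V_n\to V$ in $\cV$, and then in $C^\infty$. By elliptic regularity the positive eigenfunctions $u_n$
converge in $C^\infty$ to the positive eigenfunction of $V$. This finishes the proof of (a).

\step{Differential forms.}
We turn to (c). By Hodge duality and (a), only $p=1$ remains.
Fix closed forms $\omega_1,\ldots,\omega_{b_1}$ which represent a basis of $H^1(M,\R)$,
and let $\Gamma$ be the Gram matrix of their harmonic representatives, with $\det\Gamma=1$ if $b_1=0$.
The theorem of Cheeger and M\"uller \cite{Ch,Mu} implies that
$$\frac{\detp\Delta_1}{(\detp\Delta)^3}\cdot\frac{\vol(g)^2}{(\det\Gamma)^2}$$
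does not depend on the metric, where $\Delta_1$ acts on $1$-forms. We may fix the volume to be one.
By \eqref{key} we then have to minimize
$$\Phi=F_L-\tfrac23\log\det\Gamma ,$$
and for $b_1=0$ this has been done.

Let $b_1>0$. For the metric $u^4g$, the value of the quadratic form $\Gamma$ on a linear combination $\omega$ of the $\omega_i$
is the minimum of $\int u^2|\omega+df|^2$ over $f$. Substituting $\gvp=uf$ we get
\begin{equation}\label{gram}
\Gamma(\omega)=\min_{\gvp\in H^1}\Big\{\int u^2|\omega|^2+2\int\langle\omega,u\,d\gvp-\gvp\,du\rangle+((1-K_V)\gvp,\gvp)\Big\}.
\end{equation}
This makes sense for every $V\in\cA$, with $\|u\|_{L^6}=1$. Indeed, the second integral is $(z,\gvp)$ for a vector $z\perp u$
which depends linearly and continuously on $u$. So, with $N$ as in \eqref{N},
$$\Gamma(\omega)=\int u^2|\omega|^2-((1-N)^{-1}z,z).$$
Thus $\Gamma$ is smooth in $V$, and $\Gamma\ge0$ by density. The functional $\Phi$ is smooth on the open set where $\det\Gamma>0$,
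and its infimum there equals its infimum over smooth potentials.

Taking $\gvp=0$ in \eqref{gram} we see that $\det\Gamma\le C\|u\|_{L^2}^{2b_1}\le C'$.
Along a minimizing sequence, $F_L$ is therefore bounded and $\|u_n\|_{L^2}$ is bounded away from zero.
So (C) holds for a subsequence. For fixed $\gvp$ the expression in braces in \eqref{gram} then converges,
which makes $\det\Gamma$ upper semicontinuous. Hence the limit $V$ minimizes $\Phi$.
In directions $Z_n$ as in \eqref{gard}, the derivatives $\dot u,\ddot u,\dot z,\ddot z,\ddot N$ tend to zero in norm, and $\dot N$ tends
to zero strongly. So the first two derivatives of $\Gamma$ tend to zero, and $\Phi$ satisfies \eqref{gard}.
The regularity argument applies unchanged, with the $\omega_i$ pulled back along with $g$ and $L$.
Hence $V$ is smooth, and (c) is proved.

\medskip
We end with the example announced in the introduction. Let $g$ be the flat metric on
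$\R/\ell\Z\times\R^2/\Z^2$. By \eqref{mass}, uniformly for $\ell\ge1$ and $0<\lambda\le1$,
$$\TR(\Delta+\lambda)^{-1}=\sum_{j\in\Z}\frac1{(2\pi j/\ell)^2+\lambda}+O(\ell).$$
Integrating \eqref{var} we obtain
$$\det(\Delta+\lambda)=4\ell^{-2}\sinh^2\big(\ell\sqrt\lambda/2\big)\,e^{O(\lambda\ell)}\,\detp\Delta .$$
With $\lambda$ small and fixed, this shows that $\Lambda(M,g)/D(g)\to\infty$ as $\ell\to\infty$.
By (b), the flat metric is not a maximizer for large $\ell$.
The maximizers given by (a) are then not invariant under translations, and so they are not unique.

\end{document}
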